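# Non-archimedean uniformization by open subsets of projective varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the uniformizations of non-archimedean projective varieties by open subsets of smooth projective varieties on which the deck group acts through an algebraic group. Up to a proper map, the covering space is a product of a semiabelian variety, Schottky domains and Drinfeld spaces.

**MSC** (2020): 14G22, 20E42, 20G25, 32P05

## 1 Introduction

Let $K$ be an algebraically closed field of any characteristic, complete for a non-trivial non-archimedean absolute value. In this paper we study which open subsets of projective varieties over $K$ can uniformize a projective variety.

Three kinds of examples are classical. By Tate and Raynaud [Ra], an abelian variety is the quotient of a semiabelian variety by a lattice. By Mumford [Mum], a totally degenerate curve is the quotient of a Schottky domain in $\mathbb P^1$. By Mustafin [Mus] and Kurihara [Ku], compact quotients of Drinfeld's space over a local field are projective. Mustafin was looking for a Schottky theory in higher dimensions, and for this purpose he sketched the compactification of the Bruhat–Tits building which Werner later constructed in [W1]. One would like to know whether other discrete groups, or other ambient varieties, lead to further uniformizations.

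We show that they do not. Let $X$ be a smooth projective variety whose universal covering $\Omega$, in the sense of Berkovich, is open in a smooth projective variety $Y$. Assume that the deck group lies in an algebraic group of automorphisms of $Y$. Our main result, Theorem 7.2, gives a proper surjective morphism
$$\Omega\longrightarrow E^{an}\times\Omega_1\times\dots\times\Omega_s ,$$
equivariant for a subgroup of finite index. Here $E$ is the Raynaud uniformization of an abelian variety, and each $\Omega_i$ is a Schottky domain or a Drinfeld space over a local subfield of $K$. If $K$ has characteristic zero and $\Omega$ contains no compact curve, then $\Omega$ is itself such a product.

We assume neither that $Y$ is homogeneous, nor that the group is reductive, nor that it is defined over a local field. The local fields are produced by the proof. Theorem 7.1 treats coverings which need not be universal. It shows, for example, that a Zariski dense group cannot uniformize a projective variety in a quadric of dimension at least three, or in a Grassmannian other than a projective space.

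The closest earlier work is that of van der Put and Voskuil [PV], [Vo]. They start from a semisimple group over a local field and use stability to construct domains in its flag varieties with proper quotients. Over $\mathbb C$, Kollár and Pardon [KP] conjectured that a semialgebraic universal covering is the product of a bounded symmetric domain, an affine space and a projective variety; a proof is given in the preprint [OA]. Our theorem is a non-archimedean counterpart, with a hypothesis on the group in place of the hypothesis on the domain. See [GRT] and [Zh] for related complex results.

The proof runs as follows. First we show that the complement of $\Omega$ is a union of algebraic divisors. Then we show that the centre of the deck group accounts for the invariant part of this complement. The remaining divisors map $Y$ rationally to a flag variety $B$. By comparing monomial valuations on $B$ with the Cartan decomposition, we find that $\dim B$ is at most the rank of the group, so that $B$ is a product of projective spaces. Finally we identify the divisors with rational hyperplanes.

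Several ideas are borrowed. We regard analytic points as seminorms as in [W2], and we use Berkovich's convolution of points ([Be], 5.2), as in [RTW]. The rescaling in section 5 is modelled on Frankel's [Fr]. Section 6 is a relative of the rigidity theorems of Kleiner–Leeb [KL] and Quint [Qu], and uses Benoist's construction of loxodromic elements [Ben]. The counting argument for centralizers in 4.2 and 6.2 goes back to Selberg.

Hopf manifolds show that the projectivity of $X$ cannot be omitted. It would be interesting to know what happens for deck transformations which are only birational, or only analytic.

## 2 Seminorms and complements of hyperplanes

Analytic spaces are those of [Be], and coverings are topological coverings. Varieties are irreducible and reduced. We call a point of $S^{an}$ *generic* if it lies over the generic point of $S$. Both the generic points and the $K$-points are dense. A dominant morphism maps the set of generic points onto the set of generic points.

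We equip each finite-dimensional $K$-vector space $V$ with the maximum norm $\|\cdot\|$ for some basis. All norms on $V$ are equivalent. A subset of $PGL(V)$ is *bounded* if $\|g\|\,\|g^{-1}\|$ is bounded on it. This is the usual notion of boundedness in an affine variety, so it is preserved by images under morphisms and by preimages under finite morphisms. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants.

A point $y\in\mathbb P(V^*)^{an}$ defines a seminorm $|\cdot|_y$ on $V$ up to a scalar. We normalize it to have maximum $1$ on the basis. Then $|v|_y\le\|v\|$, and $|v|_y$ is continuous in $(v,y)$.

An *arrangement* is a compact subset $\mathcal H\subset\mathbb P(V)(K)$ which spans $V$. We also write $h\in\mathcal H$ for vectors representing its elements. Let $P_{\mathcal H}\subset\mathbb P(V^*)^{an}$ be the complement of the hyperplanes $h=0$. This is the open set where the continuous function
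$$m(y)=\min_{h\in\mathcal H}|h|_y/\|h\|$$
is positive. If $k\subset K$ is a local field and $\mathcal H=\mathbb P^n(k)$, then $P_{\mathcal H}$ is the *Drinfeld space* over $k$. A *Schottky domain* is the complement in $\mathbb P^{1,an}$ of the limit set of a Schottky group of rank at least two.

On $P_{\mathcal H}$ we have the continuous pseudometric
$$\delta(y,y')=\max_{h,h'\in\mathcal H}\log\frac{|h|_y\,|h'|_{y'}}{|h'|_y\,|h|_{y'}} .$$
It is invariant under the stabilizer $S(\mathcal H)\subset PGL(V)$ of $\mathcal H$.

**Lemma 2.1** *i) A subset of $P_{\mathcal H}$ is $\delta$-bounded iff it is relatively compact.*

*ii) Let $(y_\alpha)$ be a relatively compact family in $P_{\mathcal H}$, and let $g_\alpha\in S(\mathcal H)$. Then $(g_\alpha)$ is bounded iff $(g_\alpha y_\alpha)$ is relatively compact.*

**Proof:** i) Since $\mathcal H$ spans $V$, the function $\max_h|h|_y/\|h\|$ has a positive lower bound. Hence both conditions say that $m$ has a positive lower bound on the subset.

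ii) We have $|h|_{y_\alpha}\asymp\|h\|$ on $\mathcal H$. So $\delta(g_\alpha y_\alpha,y_\alpha)$ is bounded iff the $g_\alpha$ can be scaled such that $\|g_\alpha^{-1}h\|\asymp\|h\|$ on $\mathcal H$. Since $\mathcal H$ is invariant and spans $V$, this means that $g_\alpha$ and $g_\alpha^{-1}$ are bounded operators. $\square$

Now let $S$ be an affine variety and $W\subset\mathcal O(S)$ a finite-dimensional subspace. Let $S_W$ be the set of points of $S^{an}$ which induce a norm on $W$. For $y,y'\in S_W$ put
$$\rho_W(y,y')=\sup_{0\ne w\in W}\big|\log|w|_y-\log|w|_{y'}\big| .$$

**Lemma 2.2** *For every $\varepsilon>0$, any two points of $S_W$ are joined by a finite chain in $S_W$ whose consecutive members have distance $\rho_W\le\varepsilon$.*

**Proof:** Choose a complete algebraically closed extension $K'$ such that the two points come from $p,p'\in S(K')$. There is a smooth connected affine curve $\Sigma$ with a morphism to $S_{K'}$ whose image contains $p$ and $p'$. Lift these points to $\Sigma$. Each non-zero $w\in W$ is a non-zero function on $\Sigma$, since $w(p)\neq0$. Hence $\Sigma^{an}\setminus\Sigma(K')$ maps into $S_W$.

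If $t$ is a local parameter at $p$, then near $p$ we have $|w-w(p)|\le c|t|\,\|w\|$, whereas $|w(p)|\ge c'\|w\|$. So all points of a small disc around $p$ induce the same norm on $W$. The same holds at $p'$.

Join the Gauss points of these two discs by a path of finite length for the canonical metric. The slopes of $\log|w|$ along this path are bounded by the degree of $w$ ([BPR], section 5), hence independently of $w$. A fine subdivision of the path gives the chain. $\square$

Let $F$ be a function field over $K$ with transcendence basis $x=(x_1,\dots,x_d)$. An absolute value $y$ on $F$, extending that of $K$, is *$x$-monomial* if the monomials in the $x_i$ are orthogonal for $y$. This property persists if we multiply $x_i$ by a non-zero constant, or by a function $1+u$ with $|u|_y<1$. We write $\mathbf 1=(1,\dots,1)$.

**Lemma 2.3** *Let $W\subset F$ be a finite-dimensional subspace containing $1,x_1,\dots,x_d$.*

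*i) Fix $R\ge1$. Then $|w|_y\asymp\|w\|$, uniformly for all $w\in W$ and all $x$-monomial $y$ with $R^{-1}\le|x_i|_y\le R$.*

*ii) There are a basis $f_1,\dots,f_N$ of $W$, vectors $M_1,\dots,M_d\in\mathbb R^N$ which are linearly independent modulo $\mathbf 1$, and $x$-monomial absolute values $y_k$ for infinitely many integers $k>0$, such that the basis is orthogonal for every $y_k$ and*
$$(\log|f_j|_{y_k})_j=kM_1+k^2M_2+\dots+k^dM_d+O(1).$$

**Proof:** i) For fixed $w$, the minimal polynomial of $w$ over $K(x)$ gives an upper bound for $|w|_y$. Applying this to a basis, we get $|w|_y\le c\|w\|$.

Put $e=[F:K(x)]$. The norm $\mathrm N(w)\in K(x)$ is a polynomial of bounded degree divided by a fixed polynomial. Its Gauss norms for radii in $[R^{-1},R]$ are therefore uniformly comparable. For radii $1$, the Gauss norm of $\mathrm N(w)$ is a product of $e$ fixed norms of $w$, so it is $\asymp\|w\|^e$. For the radii of $y$, it is a product of $e$ factors $|w|_{y'}\le c\|w\|$, one of which is $|w|_y$. The lower bound follows.

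ii) For each $k$ choose an $x$-monomial $y_k$ with $\log|x_i|_{y_k}=k^i$. Fix a non-principal ultrafilter. The functions $f$ for which $|f|_{y_k}$ is bounded along the ultrafilter form a valuation ring of $F$ containing $K$. Let $\nu$ be its valuation. On $K(x)$ it has residue field $K$, and value group freely generated by the $\nu(x_i)$. Hence on $F$ it has residue field $K$ and some finite ramification index $e$.

We can therefore choose a basis $f_j$ of $W$ with distinct values $\nu(f_j)$, and write
$$f_j^e=c_j\,x^{m_j}(1+u_j),\qquad c_j\in K^\times,\quad m_j\in\mathbb Z^d,\quad \nu(u_j)>0.$$
The $m_j$ are distinct. They include $0$ and $e$ times each unit vector, because $1$ and the $x_i$ lie in $W$. For infinitely many $k$ we have $|u_j|_{y_k}<1$ for all $j$. This gives the formula, with $M_i=(m_{j,i}/e)_j$.

To prove orthogonality, adjoin roots $\xi_i$ with $\xi_i^e=x_i$ and extend $y_k$. The extension is $\xi$-monomial, and $f_j=c_j'\,\xi^{m_j}(1+u_j')$ with $c'_j\in K^\times$ and $|u'_j|<1$. Since the $m_j$ are distinct, the $f_j$ are orthogonal. $\square$

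## 3 The boundary of a cocompact domain

For the rest of the paper we fix a smooth projective variety $Y$, a non-empty connected open subset $\Omega\subseteq Y^{an}$, and a group $\Gamma$ of automorphisms of $Y$ preserving $\Omega$. We assume the following.

(a) $\Gamma$ is contained in an algebraic group (of finite type) of automorphisms of $Y$.

(b) $\Gamma$ acts freely and properly discontinuously on $\Omega$, and $\Omega/\Gamma=X^{an}$ for a projective variety $X$.

After replacing $\Gamma$ by a subgroup of finite index, we can and do assume that its Zariski closure $G$ is connected. Let $p:\Omega\to X^{an}$ be the covering map. We put $Z=Y^{an}\setminus\Omega$ and fix a compact set $Q\subseteq\Omega$ with $\Gamma Q=\Omega$.

For a globally generated line bundle $L$ on $Y$, let $d_L(y,y')$ be the infimum of all $t\ge0$ such that
$$|s|_y\,|s'|_{y'}\le e^t\,|s'|_y\,|s|_{y'}\qquad\text{for all }s,s'\in H^0(Y,L).$$
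The value $\infty$ is allowed. If $L'$ is also globally generated, then $d_L\le d_{L\otimes L'}$, as one sees by multiplying with a section of $L'$ which vanishes at neither point.

**Lemma 3.1** *There is a closed, symmetric, $G(K)$-invariant relation on $Y^{an}$, which we call closeness, such that no point of $\Omega$ is close to a point of $Z$. Besides, there are a very ample $L$ and an $\varepsilon>0$ such that points with $d_L\le\varepsilon$ are close.*

**Proof:** For a very ample $H_0$, the closed sets $\{d_{H_0^m}\le1/m\}$ decrease to the diagonal. One of them misses the compact set $Q\times Z$. So we find $H$ and $\varepsilon$ with $d_H>\varepsilon$ on $Q\times Z$.

Call $y$ and $y'$ close if $d_H(gy,gy')\le\varepsilon$ for all $g\in G(K)$. The first claim follows from $\Gamma Q=\Omega$. The bundles $g^*H$ form a bounded family, so there is a very ample $L$ such that all $L\otimes g^*H^{-1}$ are globally generated. Then $d_H(gy,gy')\le d_L(y,y')$. $\square$

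We fix this $L$ and this $\varepsilon$.

**Proposition 3.2** *Every $z\in Z$ lies on a subvariety $S$ with $S^{an}\subseteq Z$ which is a component of an intersection of members of $|L|$. In particular, $Z$ contains the Zariski closure of each of its points, and $\Omega$ contains all generic points of $Y$.*

**Proof:** Let $S$ be a component through $z$ of the common zero locus of all sections of $L$ vanishing at $z$. Choose a section $s$ with $s(z)\neq0$. Let $W$ be the space of functions on the affine variety $S\cap\{s\ne0\}$ induced by $H^0(Y,L)/s$. Both $z$ and the generic points of $S$ induce norms on $W$. Since $d_L\le2\rho_W$, Lemmas 2.2 and 3.1 show that all generic points of $S$ lie in $Z$. They are dense in $S^{an}$, and $Z$ is closed. $\square$

By a *boundary divisor* we mean an effective divisor on $Y$ whose support lies in $Z$.

**Lemma 3.3** *The boundary divisors in any linear system form a compact set. The union of all boundary divisors is closed in $Y^{an}$.*

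**Proof:** Let $P$ be the projective scheme of effective divisors of degree at most $N$, and let $I\subset P\times Y$ be the universal divisor. Since $I\to P$ is flat, $I^{an}\to P^{an}$ is open ([Du], Theorem 9.2.3). Hence the set $T$ of points in $P^{an}$ whose fibre maps into $Z$ is compact.

Suppose that $t\in T$ is not a $K$-point. Its Zariski closure $P'$ parametrizes infinitely many divisors, so some component of $I|_{P'}$ dominates $Y$. By flatness this component also dominates $P'$. It therefore has a generic point over $t$, and this point maps to a generic point of $Y$. This contradicts 3.2.

So $T$ is a compact subset of $P(K)$, which proves the first claim. By 3.2 the prime boundary divisors have bounded degree. For large $N$ their union is thus the image of the compact set $I^{an}|_T$. $\square$

Next we use the projectivity of $X$. The following lemma is proved by Levi's classical argument. For general non-archimedean extension theorems see [Ba].

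**Lemma 3.4** *Let $\mathbb B$ be the closed unit bidisc with coordinates $u,v$, and let $\Theta\subset\mathbb B(K)$ be compact. If $f:\mathbb B\setminus\Theta\to\mathbb P^{M,an}$ is analytic, then its restriction to $\{v=0\}\setminus\Theta$ extends analytically to a disc around the origin.*

**Proof:** The curve $\{v=0\}\setminus\Theta$ is connected. Let $f_0$ be a homogeneous coordinate which does not vanish identically on it. The non-zero values of $|u|$ on $\Theta$ accumulate only at $0$. After shrinking and rescaling first $u$ and then $v$, we can therefore assume that $\{|u|=1\}\subset\mathbb B$ meets neither $\Theta$ nor the zeros of $f_0$. On this set we expand
$$f_l/f_0=\sum_{i\in\mathbb Z}a_i(v)u^i .$$

Choose a closed disc $D$ in the $v$-line which avoids the projection of $\Theta$. On $\{|u|\le1\}\times D$ line bundles are trivial, so $f_0$ is given there by a function without zeros on $|u|=1$. It has the same number $N$ of zeros on each disc $v=c$, where $c\in D(K)$.

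For such $c$, the Laurent series becomes a power series after multiplication by a non-zero polynomial of degree at most $N$. Equivalently, the matrix $(a_{-i-j}(c))_{i\ge1,\,0\le j\le N}$ has rank at most $N$. Its maximal minors are analytic in $c$, so they also vanish at $c=0$.

Hence on the circle $\{|u|=1,\ v=0\}$ each $f_l/f_0$ agrees with a meromorphic function on the disc. By connectedness they agree off $\Theta$. A meromorphic map from a disc to projective space is a morphism. $\square$

**Theorem 3.5** *$Z$ is the union of the boundary divisors.*

**Proof:** Suppose not. By 3.2 and 3.3 there is a $K$-point $z\in Z$ with a neighbourhood meeting no boundary divisor. In this neighbourhood, $Z$ is covered by subvarieties of codimension at least two.

Over a large complete algebraically closed extension $K'$, intersect $\dim Y-2$ members of $|L|$ through $z$ which are generic over $K$. We obtain a surface which is smooth at $z$ and meets every $K$-subvariety of codimension at least two in a finite set. A small closed bidisc around $z$ in this surface therefore meets $Z_{K'}$ in a compact set of $K'$-points.

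Apply 3.4 to the covering map $p$ over $K'$. Let $\zeta_t\in\Omega_{K'}$ be the Gauss point of the disc of radius $t$ around $z$ in the line $v=0$. Then $p(\zeta_t)$ converges as $t\to0$. Since $p$ is a covering map, the path $\zeta_t$ converges in $\Omega_{K'}$. But its limit is $z$, a contradiction. $\square$

## 4 The centre

Let $C$ be the reduced identity component of the centre of $G$, and put $A=\Gamma\cap C(K)$. By Zariski density, $A$ has finite index in the centre of $\Gamma$.

**Lemma 4.1** *The group $C$ preserves every boundary divisor $D$, and $G$ preserves the linear system $|D|$.*

**Proof:** The projection $(C\times Y)^{an}\to C^{an}$ is proper. Hence there is an open neighbourhood $\mathcal N$ of $1$ in $C^{an}$ such that $c^{-1}Q\subseteq\Omega$ for all $c\in\mathcal N(K)$. Since $c$ commutes with $\Gamma$, we get $c^{-1}\Omega\subseteq\Omega$, that is, $cZ\subseteq Z$.

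We may assume that $D$ is prime. By density of $K$-points, the action maps the open subset $\mathcal N\times D^{an}$ of $(C\times D)^{an}$ into $Z$. If $D$ were not invariant, then $C\times D\to Y$ would be dominant, and $Z$ would contain a generic point of $Y$. This contradicts 3.2.

Finally, $G=C\cdot G_{\rm aff}$, where $G_{\rm aff}$ is the largest connected linear subgroup (see [Br], section 3). A connected linear group preserves all divisor classes. $\square$

Consider the open set $Y^\circ=G(K)\cdot\Omega$.

**Proposition 4.2** *There is a compact set $Q^\circ\subseteq Y^\circ$ with $A\,Q^\circ=Y^\circ$.*

**Proof:** Since $K$ is algebraically closed, for $\eta\in G^{an}$ and $y\in Y^{an}$ the tensor product norm on the completed residue fields is multiplicative. It defines a point $\eta\otimes y$ of $(G\times Y)^{an}$ which depends continuously on $y$ ([Po], section 3). Let $\eta*y$ be its image under the action map $\mu$. For $g\in G(K)$ we have $g(\eta*y)=(g\eta)*y$. If $g$ is central, this equals $\eta*(gy)$.

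Fix a generic $\eta$. Then $\eta*y$ is a generic point of the smallest $G$-stable subvariety containing $y$. By 3.2 and the density of $K$-points, this subvariety lies in $Z$ iff $gy\in Z$ for all $g\in G(K)$. Hence
$$\eta*y\in\Omega\iff y\in Y^\circ. \tag{1}$$

We claim that for each $g\in G(K)$ the points $\eta*y$ and $g(\eta*y)$ are joined by a chain of close points whose length does not depend on $y$.

Let $U\subseteq G$ be a non-empty affine open subset. For large $N$, the bundle $\mathrm{pr}_Y^*L^N\otimes\mu^*L^{-1}$ on $U\times Y$ is generated by finitely many sections $u_j$. All products $u_j\,\mu^*s$ with $s\in H^0(Y,L)$ lie in $W\otimes H^0(Y,L^N)$ for some finite-dimensional $W\subset\mathcal O(U)$.

For $\eta_1\in U_W$, the seminorm induced by $\eta_1\otimes y$ on this space is the tensor product of those induced by $\eta_1$ and $y$. Replacing $\eta_1$ by $\eta_2$ changes its logarithm by at most $\rho_W(\eta_1,\eta_2)$. Using a linear combination of the $u_j$ which vanishes at neither point, we obtain
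$$d_L(\eta_1*y,\ \eta_2*y)\le2\rho_W(\eta_1,\eta_2).$$
The claim follows from 2.2, applied to $\eta$ and $g\eta$.

Since $G$ is noetherian, there is a finite set $\Sigma\subseteq\Gamma$ whose centralizer in $\Gamma$ is the centre. Let $m$ bound the lengths of the chains for $g\in\Sigma$. By 3.1, the points reachable from $Q$ in $m$ steps form a compact subset $Q_m$ of $\Omega$.

Let $y\in Y^\circ$, and write $\eta*y=\gamma q$ with $\gamma\in\Gamma$ and $q\in Q$. Then $\gamma^{-1}g\gamma\,q\in Q_m$ for all $g\in\Sigma$. By proper discontinuity, the tuple $(\gamma^{-1}g\gamma)_{g\in\Sigma}$ lies in a finite set independent of $y$. So $\gamma$ lies in one of finitely many cosets of $A$.

Thus $\eta*Y^\circ\subseteq AQ'$ for a compact set $Q'\subseteq\Omega$. Put $Q^\circ=\{y\in Y^{an}:\eta*y\in Q'\}$. This set is compact, and it lies in $Y^\circ$ by (1). Since $y\mapsto\eta*y$ commutes with $A$, we have $AQ^\circ=Y^\circ$. $\square$

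## 5 The map to a product of projective spaces

For a boundary divisor $D$, let $V_D\subseteq H^0(Y,\mathcal O(D))$ be spanned by the equations of the divisors $gD$ with $g\in G(K)$. By Zariski density, the $\gamma D$ with $\gamma\in\Gamma$ suffice. So the boundary divisors in $\mathbb P(V_D)$ form a $\Gamma$-invariant arrangement $\mathcal H_D$, by 3.3.

The base locus $\bigcap gD$ does not meet $Y^\circ$. We get a $G$-equivariant rational map $\Phi_D:Y\dashrightarrow\mathbb P(V_D^*)$ which is defined on $Y^\circ$ and maps $\Omega$ into $P_{\mathcal H_D}$. Let $B_D$ be the closure of its image. By 4.1, the irreducible set $G\cdot D$ is fixed pointwise by $C$. It therefore lies in one eigenspace of each element of $C$, so $C$ acts trivially on $B_D$.

Choose $D$ such that $d=\dim B_D$ is maximal, allowing $D=0$. We write $V,\mathcal H,\Phi,B$ for the corresponding objects. Choose $h_0,\dots,h_d\in\mathcal H$ such that the $x_i=h_i/h_0$ form a transcendence basis of $K(B)$. By 3.2, all generic points of $B$ lie in $\Phi(\Omega)$.

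**Lemma 5.1** *We have $\Phi(Y^\circ)=B^{an}$, and $G$ acts transitively on $B$.*

**Proof:** By 4.2, the set $\Phi(Y^\circ)=\Phi(Q^\circ)$ is compact. It is also dense, which proves the first claim.

It follows that a closed $G$-orbit $O\subseteq B$ meets $\Phi(\Omega)$. By cocompactness, $\Phi(\Omega)$ lies within bounded $\delta$-distance of the $\Gamma$-invariant set $O^{an}\cap\Phi(\Omega)$. The map $(\log|x_i|)_i:\Phi(\Omega)\to\mathbb R^d$ is Lipschitz for $\delta$. It is surjective, since monomial points are generic.

So $\mathbb R^d$ lies within bounded distance of the image of $O^{an}\cap\Phi(\Omega)$. By the theorem of Bieri and Groves [BG], this image is contained in finitely many polyhedra of dimension at most $\dim O$. Hence $\dim O=d$. $\square$

**Theorem 5.2** *There is an isomorphism $B\cong\prod_{i=1}^s\mathbb P(U_i^*)$ with $\dim U_i\ge2$, such that $G$ maps onto $\prod PGL(U_i)$. Besides, $\mathcal H$ contains an element $\ell_1^{m_1}\cdots\ell_s^{m_s}$ with $\ell_i\in U_i$ and all $m_i>0$.*

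**Proof:** The image of $G$ in $PGL(V)$ acts faithfully and transitively on $B$. Its radical has a fixed point and is normal, hence trivial. Let $\tilde G$ be the simply connected cover of this semisimple group, and let $T\subset\tilde G$ be a maximal torus, of dimension $r$. We will show that $d\le r$, passing to subsequences whenever necessary.

Apply 2.3 ii) to $W=V/h_0$. The points $y_k$ are generic, so there are $\gamma_k\in\Gamma$ with $y_k'=\gamma_ky_k\in\Phi(Q)$. Since $\mathcal H$ is compact, suitable multiples $h_{i,k}$ of $\gamma_kh_i$ converge to vectors $h_i'\in\mathcal H$.

The point $y'_k$ is monomial for the functions $h_{i,k}/h_{0,k}$. On $\Phi(Q)$ we have $|h_i'|\asymp1$, whereas $|h_{i,k}-h_i'|$ tends uniformly to zero. Hence for large $k$ the point $y'_k$ is monomial for the fixed functions $h_i'/h_0'$, with radii bounded above and below. In particular these functions form a transcendence basis. Now 2.3 i) gives $|v|_{y'_k}\asymp\|v\|$ on $V$. In other words,
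$$|v|_{y_k}\asymp c_k\|\gamma_kv\| \tag{2}$$
for suitable $c_k>0$.

By the Cartan decomposition ([BT], 7.3.4), we can lift $\gamma_k$ to an element $b_kt_kb'_k$ of $\tilde G(K)$, with $t_k\in T(K)$ and with $b_k,b_k'$ bounded. Let $\chi_1,\dots,\chi_N$ be the weights of $T$ on $V$. The elementary divisors of a matrix are determined by the norms of its exterior powers. So their absolute values change by bounded factors under multiplication with bounded matrices.

We compare elementary divisors in (2), using the orthogonal basis from 2.3 ii). After renumbering the weights, we find
$$(\log|\chi_j(t_k)|)_j=kM_1+\dots+k^dM_d+O(1)\quad\text{in }\mathbb R^N/\mathbb R\mathbf 1. \tag{3}$$
The left hand side lies in the image $\mathfrak a$ of $X_*(T)\otimes\mathbb R$, which has dimension $r$. Since (3) holds for infinitely many $k$, all $M_i$ lie in $\mathfrak a$. Hence $d\le r$.

A flag variety of a simple group of rank $n$, other than a point, has dimension at least $n$. Equality holds only for type $A_n$ and $\mathbb P^n$. Let $P\subset\tilde G$ be the reduced stabilizer of a point of $B$. It follows that $d=r$, that $\tilde G=\prod SL_{n_i+1}$, and that $\tilde G/P=\prod\mathbb P^{n_i}$.

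The bijection $\tilde G/P\to B$ may be inseparable. In any case $B$ is a smooth toric variety whose fan is that of $\prod\mathbb P^{n_i}$, possibly for a different lattice. The primitive ray generators of each factor satisfy one positive linear relation, and smoothness forces its coefficients to be equal. So $B\cong\prod\mathbb P(U_i^*)$ with $\dim U_i=n_i+1$. For dimension reasons, $G$ maps onto $\prod PGL(U_i)$.

Now $V$ is a base point free subspace of $\bigotimes\mathrm{Sym}^{m_i}U_i$, where all $m_i>0$. Since $d=r$, the $M_i$ span $\mathfrak a$. By (3), $\log|\chi(t_k)|$ therefore tends to $+\infty$ or $-\infty$ for every non-trivial character $\chi$ of $T$.

Choose bases of the $U_i$ consisting of $T$-eigenvectors. Then one monomial $\ell=\prod\ell_i^{m_i}$ has a $t_k$-eigenvalue which dominates those of all other monomials by a factor tending to infinity. The coefficient of $\ell$ is the value at a point of $B$, so it is a non-zero linear form on $V$.

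Since $b'_k$ is bounded, some member $h$ of a fixed basis of $V$ in $\mathcal H$ has the property that the $\ell$-coefficient of $b_k'h$ is bounded away from zero. Then the distance between $\gamma_kh$ and $b_k\ell$ in projective space tends to zero. A limit of the $\gamma_kh$ in the compact set $\mathcal H$ has the required form. $\square$

Let $\mathcal H_i\subset\mathbb P(U_i)(K)$ be the set of all $\ell_i$ occurring in such elements of $\mathcal H$. It is compact, since $(\ell_i)\mapsto\prod\ell_i^{m_i}$ is a finite morphism. It is $\Gamma$-invariant, hence Zariski dense. We put
$$\Omega_i=P_{\mathcal H_i},\qquad\mathcal D=\Omega_1\times\dots\times\Omega_s\subseteq B^{an}.$$

**Proposition 5.3** *We have $\Omega=Y^\circ\cap\Phi^{-1}(\mathcal D)$. The morphism $\Omega/A\to\mathcal D$ is proper and surjective, and $\Gamma/A$ acts properly discontinuously and cocompactly on $\mathcal D$.*

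**Proof:** By construction $\Phi(\Omega)\subseteq\mathcal D$. Suppose that $y\in Y^\circ\cap Z$ maps to $\mathcal D$. By 3.5, $y$ lies on a boundary divisor $D'$.

Let $B'\subseteq B\times B_{D'}$ be the closure of the image of $(\Phi,\Phi_{D'})$, and let $v,v'$ be equations of $D,D'$. Since $G$ is irreducible, the sections $gv\otimes gv'$ of $\mathcal O(1,1)$ have no common zero. They define a finite morphism $B'\to B_{D+D'}$. By the maximality of $d$, the projection $B'\to B$ is generically finite. So a connected subgroup of $G$ acting trivially on $B$ also acts trivially on $B_{D'}$. It follows that the image of $G$ in $\prod PGL(U_i)\times PGL(V_{D'})$ is finite over $\prod PGL(U_i)$.

Since $\Omega$ is dense, $y$ is the limit of a net $\gamma_\alpha q_\alpha$ with $q_\alpha\in Q$. We may assume that its image in $\mathcal D$ is relatively compact. By 2.1, the $\gamma_\alpha$ are bounded in $\prod PGL(U_i)$, hence in $PGL(V_{D'})$. Again by 2.1, we get $\Phi_{D'}(y)\in P_{\mathcal H_{D'}}$. This contradicts $y\in D'$.

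Surjectivity now follows from 5.1. The preimage of a compact set $Q_1\subseteq\mathcal D$ is $A\cdot(Q^\circ\cap\Phi^{-1}Q_1)$, which is compact modulo $A$. As our spaces have no boundary, $\Omega/A\to\mathcal D$ is proper. The last claim follows, since $\Gamma/A$ acts properly discontinuously and cocompactly on $\Omega/A$. $\square$

## 6 The hyperplanes at infinity

Let $\Delta$ be the image of $\Gamma$ in $\prod PGL(U_i)$. By 2.1 and 5.3, its bounded subsets are finite. We fix an index $i$ and write $U=U_i$ and $\dim U=n+1$. The image $\Delta_U$ of $\Delta$ in $PGL(U)$ is Zariski dense.

A *lattice* in $U$ is a free submodule of full rank over the valuation ring of $K$. We call it *special* if it has a basis in $\mathcal H_i$. By Nakayama's lemma, the sum of two special lattices is special. This is a form of Mustafin's convexity [Mus]. Fix a special lattice $L_0$. A family of lattices is *bounded* if it has the form $(g_\alpha L_0)$ with $(g_\alpha)$ bounded in $PGL(U)$.

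**Lemma 6.1** *For every family $(M_\alpha)$ of special lattices there are $\sigma_\alpha\in\Delta$ such that $(\sigma_\alpha^{-1}M_\alpha)$ is bounded and $(\sigma_\alpha)$ is bounded in $PGL(U_j)$ for all $j\ne i$.*

**Proof:** The Gauss point $y_M$ of a lattice $M$ is generic, so it lies in $\Omega_i$. Suppose that $M$ has a basis $e_j\in\mathcal H_i$ and that $y_M$ lies in a given compact subset of $\Omega_i$. For $v=\sum a_je_j$ we then have
$$\|v\|\ge|v|_{y_M}=\max|a_je_j|_{y_M}\ge c\max\|a_je_j\|\ge c\|v\|.$$
So these lattices form a bounded family.

Now choose points of $\mathcal D$ with $i$-th projection $y_{M_\alpha}$ and with fixed projections to the other factors. Choose $\sigma_\alpha^{-1}$ moving them into a compact set, and apply 2.1 to the other factors. $\square$

We call an element of $PGL(U)$ *loxodromic* if its eigenvalues have $n+1$ distinct absolute values.

**Lemma 6.2** *The eigenlines of a loxodromic element of $\Delta_U$ belong to $\mathcal H_i$.*

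**Proof:** Let $\gamma\in\Delta$ act on $U$ with eigenvectors $e_0,\dots,e_n$ and eigenvalues satisfying $|\lambda_0|>\dots>|\lambda_n|$. Let $L_1$ be the lattice generated by the $e_l$. Fix $j\ge1$ and put
$$M_k=L_1+\lambda_j^{-k}\gamma^kL_1 .$$
This lattice is diagonal, and the logarithms of the absolute values of its diagonal entries form the vector $k\,u^{(j)}$, where $u^{(j)}_l=\max(0,\log|\lambda_l/\lambda_j|)$.

The lattices $M_k$ stay within bounded distance of the special lattices $L_0+\lambda_j^{-k}\gamma^kL_0$. By 6.1 there are $\sigma_k\in\Delta$, bounded in the other factors, such that $(\sigma_k^{-1}M_k)$ is bounded. Since $\gamma$ moves all diagonal lattices by the same distance, $\sigma_k^{-1}\gamma\sigma_k$ is bounded in every factor. It therefore takes only finitely many values.

Hence along a subsequence $\sigma_k=z_k\sigma$, where $\sigma$ is fixed and $z_k\in\Delta$ commutes with $\gamma$. Then $z_k$ is diagonal on $U$, and its vector of logarithmic eigenvalues is $k\,u^{(j)}+O(1)$ modulo $\mathbf 1$.

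The vectors $u^{(1)},\dots,u^{(n)}$ form a basis of $\mathbb R^{n+1}/\mathbb R\mathbf 1$. So the logarithmic eigenvalues of the diagonal elements of $\Delta_U$ form a spanning subgroup, which meets every open cone. For each $l$ we thus find a diagonal $z\in\Delta_U$ whose $l$-th eigenvalue is strictly dominant. If $h\in\mathcal H_i$ has non-zero $l$-th coordinate, then $z^mh$ converges to $e_l$ in $\mathbb P(U)$. $\square$

**Proposition 6.3** *If $n\ge2$, then in suitable coordinates $\mathcal H_i=\mathbb P^n(k)$ for a local field $k\subset K$.*

**Proof:** We first prove the following claim.

$(\ast)$ Let $a\ne b$ be points of $\mathcal H_i$, and let $H$ be a hyperplane of $\mathbb P(U)$ spanned by $c_1,\dots,c_n\in\mathcal H_i$, with $a\notin H$. Then the line $ab$ meets $H$ in a point of $\mathcal H_i$.

After renumbering the $c_j$, both $f=(a,b,c_2,\dots,c_n)$ and $f'=(a,c_1,\dots,c_n)$ are bases. Put $F_j=\langle f_0,\dots,f_{j-1}\rangle$ and $F'_j=\langle f'_j,\dots,f'_n\rangle$. Then $U=F_j\oplus F'_j$ for $1\le j\le n$.

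Fix $\pi\in K$ with $0<|\pi|<1$. Let $t_k$ and $t'_k$ be the maps with matrix $\mathrm{diag}(1,\pi^k,\dots,\pi^{nk})$ in the bases $f$ and $f'$, respectively. By 6.1 there are bounded $b_k,b_k'\in GL(U)$ such that $t_kb_k$ and $b'_kt'_k$ represent elements of $\Delta_U$.

For $g\in\mathrm{End}(U)$, let $P_k(g)$ be the product of the leading principal minors of $b_kgb_k'$, written from the basis $f'$ to the basis $f$. The $P_k$ are homogeneous polynomials of a fixed degree whose norms are bounded away from zero. By Zariski density, evaluation at finitely many representatives of elements of $\Delta_U$ defines a norm on the space of such polynomials. So for one such $g$ and infinitely many $k$, all these minors are bounded away from zero. Put
$$\gamma_k=t_k\,b_k\,g\,b_k'\,t_k'\in\Delta_U .$$

After scaling, $\bigwedge^j\gamma_k$ converges to the operator which sends $f'_0\wedge\dots\wedge f'_{j-1}$ to $f_0\wedge\dots\wedge f_{j-1}$ and kills the other basis vectors. This operator has rank one. Its trace is non-zero, because $U=F_j\oplus F'_j$.

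Hence for large $k$ each $\bigwedge^j\gamma_k$ has a simple dominant eigenvalue, so $\gamma_k$ is loxodromic. The span of its first $j$ eigenlines converges to $F_j$, and the span of the others converges to $F'_j$. Its second eigenline thus converges to $F_2\cap F_1'=ab\cap H$. Since $\mathcal H_i$ is closed, 6.2 proves $(\ast)$.

It follows that two distinct coplanar lines spanned by points of $\mathcal H_i$ meet in $\mathcal H_i$, since we can extend one of them to a hyperplane as in $(\ast)$.

Being Zariski dense, $\mathcal H_i$ contains a projective frame, which we take as the standard frame. By $(\ast)$, $\mathcal H_i$ is stable under projection to coordinate subspaces. Von Staudt's construction of addition and multiplication shows that it meets each coordinate plane in $\mathbb P^2(k)$ for a subfield $k$. Planes with a common coordinate line give the same field. Projecting to coordinate lines, we get $\mathcal H_i\subseteq\mathbb P^n(k)$.

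Conversely, consider a $k$-point with at least three non-zero coordinates. It is the intersection of two lines, each joining a coordinate point to a $k$-point with fewer non-zero coordinates. By induction, $\mathcal H_i=\mathbb P^n(k)$. Since this set is infinite and compact, $k$ is a local field. $\square$

**Proposition 6.4** *The groups $S(\mathcal H_j)$ are locally compact, and $\Delta$ is discrete and cocompact in their product. If $n=1$, then $\Omega_i$ is a Schottky domain.*

**Proof:** A bounded sequence in $S(\mathcal H_j)$ has a subsequence along which the images of a frame in $\mathcal H_j$ converge to a frame. So closed bounded subsets of $S(\mathcal H_j)$ are compact. In particular, the stabilizer $S_j^0$ of a lattice class is a compact open subgroup. By 2.1 and 5.3, $\Delta$ is discrete and cocompact.

Intersect $\Delta$ with the open subgroup $S(\mathcal H_i)\times\prod_{j\ne i}S_j^0$ and project to $S(\mathcal H_i)$. We obtain a discrete cocompact subgroup, which acts properly discontinuously and cocompactly on the connected space $\Omega_i$. It is therefore finitely generated.

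For $n=1$ it contains a Schottky group of finite index ([GP], I.3.1). The limit set of this group lies in the closed invariant infinite set $\mathcal H_i$. So $\Omega_i$ is an invariant open subset of its connected domain of discontinuity. As the quotient of $\Omega_i$ is compact, it is the whole domain. The rank is at least two, since $\mathcal H_i$ is infinite. $\square$

## 7 The uniformization theorem

We keep the assumptions (a) and (b) of section 3. Recall that we have passed to a subgroup of finite index with connected Zariski closure $G$. Results 5.2, 5.3, 6.3 and 6.4 together give the following statement.

**Theorem 7.1** *There are a surjective homomorphism $G\to\prod_{i=1}^sPGL_{n_i+1}$, an equivariant rational map $\Phi:Y\dashrightarrow\prod\mathbb P^{n_i}$ and a central subgroup $A\subseteq\Gamma$ with the following properties.*

*i) $\Phi$ induces a proper surjective morphism $\Omega/A\to\mathcal D=\Omega_1\times\dots\times\Omega_s$.*

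*ii) If $n_i=1$, then $\Omega_i$ is a Schottky domain. If $n_i\ge2$, then $\Omega_i$ is the Drinfeld space over a local field $k_i\subset K$.*

*iii) $\Gamma/A$ acts on $\mathcal D$ with finite kernel, through a properly discontinuous cocompact group $\Delta$.*

For universal coverings we can also identify the central part.

**Theorem 7.2** *Assume that $\Omega$ is simply connected. Then there are an abelian variety $J$, with Raynaud uniformization $J^{an}=E^{an}/\Lambda$, and a proper surjective morphism*
$$\Psi:\Omega\longrightarrow E^{an}\times\Omega_1\times\dots\times\Omega_s .$$
*It is equivariant for a homomorphism $\Gamma\to\Lambda\times\Delta$ with finite kernel and with image of finite index.*

**Proof:** By 3.5 and 4.1, the group $C^{an}$ acts on $\Omega$. It commutes with $\Gamma$, so it acts on $X^{an}$. Since automorphism schemes are compatible with analytification ([Co], section 4.1), this action is given by a homomorphism $C^{an}\to\mathrm{Aut}^0(X)^{an}$. Let $C'$ be the Zariski closure of its image. This is a connected commutative group.

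Choose $y\in\Omega(K)$ such that the orbit $Cy$ has minimal dimension. The boundary of this orbit contains no $K$-point of $\Omega$, so $(Cy)^{an}$ is closed in $\Omega$. It lies in a fibre of $\Phi$, hence it is compact modulo $A$. By the proper mapping theorem and GAGA, its image in $X$ is a closed subvariety $O$. Then $O$ is a closed $C'$-orbit, hence an abelian variety.

By the theorem of Nishi and Matsumura ([Br], Theorem 2), there is a $C'$-equivariant morphism $f:X\to J$, where $J$ is the quotient of $C'/C'_{\rm aff}$ by a finite subgroup scheme. Its restriction to $O$ is an isogeny, up to translation.

The Raynaud uniformization of an abelian variety is its universal covering, and the fundamental group is the lattice ([Be], 6.5). An isogeny divides multiplication by an integer. Hence $\pi_1(O^{an})\to\pi_1(J^{an})=\Lambda$ is injective.

Since $\Omega$ is simply connected, $f$ lifts to $\tilde f:\Omega\to E^{an}$, equivariant for a homomorphism $\theta:\Gamma\to\Lambda$. For $a\in A$, a path from $y$ to $ay$ in $(Cy)^{an}$ projects to a loop in $O^{an}$ which represents $a$ in $\pi_1(X^{an})=\Gamma$. If $\theta(a)=0$, this loop is trivial. So $\theta$ is injective on $A$.

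Put $\Psi=(\tilde f,\Phi)$. By 5.3, the preimage under $\Phi$ of a compact set has the form $AQ_1$ with $Q_1$ compact. Since $\theta$ is injective on $A$, a compact subset of $E^{an}$ meets only finitely many of the sets $\tilde f(aQ_1)$. Hence $\Psi$ is proper.

In particular $\tilde f((Cy)^{an})$ is a closed analytic subset of $E^{an}$. It maps onto $J^{an}$, so for dimension reasons it equals $E^{an}$. For $c\in C(K)$, the maps $\tilde f\circ c$ and $\tilde f$ differ by a translation, because this holds modulo $\Lambda$ and $\Omega$ is connected. By what we have just seen, every translation by $E(K)$ arises in this way. Since $\Phi$ is surjective and $C$-invariant, the image of $\Psi$ contains all $K$-points. It is closed, so $\Psi$ is surjective.

The kernel of $\Gamma\to\Lambda\times\Delta$ preserves the compact fibres of $\Psi$, so it is finite. The image acts cocompactly on $E^{an}\times\mathcal D$, so it has finite index. $\square$

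The fibres of $\Psi$ cannot be avoided in general. For example, any projective representation of a Schottky group gives a flat projective bundle over a Mumford curve, and this bundle satisfies our hypotheses.

**Corollary 7.3** *Assume that $K$ has characteristic zero and that $\Omega$ is simply connected. Then $\Omega\cong\Omega_0\times\Omega_1\times\dots\times\Omega_s$, where $\Omega_0$ is proper over $E^{an}$. If $\Omega$ contains no compact curve, then $\Omega_0$ is the Raynaud uniformization of an abelian variety.*

**Proof:** Removing one hyperplane of $\mathcal H_i$ from each factor of $B$, we obtain an affine space containing $\mathcal D$. By the Levi decomposition of $G_{\rm aff}$, its group of translations lifts to $G$. The proof of 4.2 shows that the complement of $Y^\circ$ is a union of $G$-stable subvarieties. So the lifted group trivializes $Y^\circ\to B^{an}$ over the affine space. By 5.3 we get $\Omega\cong\Omega_0\times\mathcal D$, where $\Omega_0$ is the fibre through the point $y$ from the previous proof. In particular, $\Omega_0$ is smooth, connected and simply connected.

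If there are no compact curves, then $\Omega_0\to E^{an}$ has finite fibres, so $\dim\Omega_0=\dim E=\dim Cy$. Hence $\Omega_0=(Cy)^{an}$. This is a connected component of $p^{-1}(O^{an})$, and therefore the universal covering of the abelian variety $O$. $\square$

We end with the case of flag varieties, where no assumption on the topology of $\Omega$ is needed.

**Corollary 7.4** *Let $Y=G/P$ be a flag variety of a simple adjoint group $G$, and let $\Gamma\subset G(K)$ be a Zariski dense subgroup satisfying (b). Then $G$ is of type $A_n$, and $\Omega$ is the preimage of a Drinfeld space, or of a Schottky domain if $n=1$, under an equivariant morphism $Y\to\mathbb P^n$. If $P$ is maximal, then $Y\cong\mathbb P^n$.*

**Proof:** Here $A$ is trivial, so $Y^\circ=Y^{an}$ by 4.2, and $\Phi$ is a morphism. Since $\Gamma$ is infinite, 7.1 iii) gives $s\ge1$. The simple group $G$ maps onto $\prod PGL_{n_i+1}$, so $s=1$ and $G$ is of type $A_n$. The description of $\Omega$ follows from 5.3. If $P$ is maximal, then $\Phi$ is finite, so $Y$ is a flag variety of type $A_n$ and dimension $n$. $\square$
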